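\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\dd{\delta}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\tr{\operatorname{Tr}}

\begin{document}
\title[Positive Ricci Curvature on Toric Varieties]{Positive Ricci Curvature on Toric Varieties and Moment-Angle Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth projective variety underlying a Fano orbifold with normal crossing branch divisor has a Riemannian metric of positive Ricci curvature. The proof smooths the cone angles of a K\"ahler metric through non-K\"ahler metrics. In particular, every smooth projective toric variety has an invariant metric of positive Ricci curvature, which is the projective case of a conjecture of Bazaikin and Matvienko. An adiabatic limit gives such a metric on the moment-angle manifold of every simple polytope. We also prove Stolz's conjecture on the Witten genus for all smooth projective toric varieties.
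\end{abstract}

\maketitle

\section{Introduction}

Metrics of positive Ricci curvature are hard to construct. Yau's theorem provides them on Fano manifolds, but in each dimension these fall into finitely many diffeomorphism types. Two observations let us take Yau's theorem much further. First, a cone angle along a submanifold of codimension two can be smoothed without losing positive Ricci curvature, whatever the normal bundle may be. This is usually impossible through K\"ahler metrics, but it can be done through Riemannian ones. Second, many varieties that are far from Fano become Fano once small cone angles are introduced.

Our starting point is Redden's study \cite{Red08} of the adiabatic metrics
\[ g_\dd=\dd^{-2}\pi^*g_M\oplus g_G \]
on a principal bundle. Its application in \cite{Red11} is aimed at Stolz's conjecture \cite{Sto96} that a string manifold with $\Ric>0$ has vanishing Witten genus. Behind both lies the question of which simply connected manifolds have $\Ric>0$ at all. Manifolds with large torus actions are a natural test case, since they have arbitrarily large Betti numbers and are described combinatorially. Bazaikin and Matvienko constructed invariant metrics with $\Ric>0$ on quasitoric 4-manifolds and conjectured that they exist on all quasitoric manifolds \cite{BM07}; see also \cite{Wie23}. The basic examples of quasitoric manifolds are the smooth projective toric varieties.

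Here are the results in more detail. In Section \ref{section:cone} we consider an orbifold with cone angle $2\pi/m$ along a suborbifold of codimension two. Theorem \ref{thm:smoothing} says that $\Ric>0$ survives when this singularity is erased. Other singular strata may cross the one being erased, so the theorem can be applied repeatedly.

In Section \ref{section:fano} we combine this with Yau's theorem. Let $X$ be a smooth projective variety, $D=D_1+\cdots+D_k$ a simple normal crossing divisor, and $m_i$ positive integers. Theorem \ref{thm:fano} states that
\[ -\Big(K_X+\sum_i\big(1-\tfrac1{m_i}\big)D_i\Big)\text{ is ample}\quad\Longrightarrow\quad X\text{ has a metric with }\Ric>0. \]
The metric is invariant under any given compact group of automorphisms preserving each $D_i$. By Corollary \ref{cor:logCY}, this applies whenever $-(K_X+D)$ is nef and some positive combination of the $D_i$ is ample. It also applies to every smooth projective toroidal spherical variety (Corollary \ref{cor:spherical}).

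Section \ref{section:toric} treats torus actions. Theorem \ref{thm:toric} states that
\[ \text{\emph{every smooth projective toric variety has an invariant metric with }}\Ric>0. \]
Equivalently, this holds for every closed symplectic toric manifold. Theorem \ref{thm:momentangle} gives the same conclusion for the moment-angle manifold of every simple polytope. There we use a perturbation of $g_\dd$. The theorem on harmonic 1-forms in \cite{Red08} concerns exact Chern--Weil 2-forms. We are in the opposite case, where no nonzero combination of these forms is exact, and their harmonic representatives supply the Ricci curvature of the fibers.

These results make Stolz's conjecture into a prediction about all string projective toric varieties. We confirm it in Theorem \ref{thm:string} by showing that such a variety is a $\PP^1$-bundle. Wiemeler proved the vanishing of the Witten genus for toric Fano manifolds \cite{Wie23}.

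To our knowledge, positive Ricci curvature was known on toric varieties only in special cases. These include Fano varieties \cite{Yau78}, iterated projective bundles \cite{Nas79}, surfaces \cite{BM07}, and those diffeomorphic to the connected sums and plumbings of \cite{Bur19,Rei23}. For moment-angle manifolds, particular examples were treated in \cite{BM11}, and torus actions of cohomogeneity two in \cite{CGG20}. Several of our ingredients are not new. Positively curved conical K\"ahler metrics on toric varieties are well known \cite{DGSW18}. Fano orbifolds were used by Boyer, Galicki and Nakamaye to obtain $\Ric>0$ on circle bundles \cite{BGN03}. Conical metrics are smoothed within the K\"ahler category in \cite{CDS15,Tia15}, where the underlying manifold is Fano. The new point is that a Riemannian smoothing needs no positivity of the underlying variety.

We do not prove the Bazaikin--Matvienko conjecture in full. Our argument needs a K\"ahler form, and it does not reach quasitoric manifolds that are not equivariantly diffeomorphic to projective toric varieties.

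\section{Cone Angles and Ricci Curvature}\label{section:cone}

All orbifolds in this section are compact, effective, without boundary, and of dimension $d+2\geq3$. A tensor on an orbifold is a compatible collection of invariant smooth tensors on its charts. Throughout, $G$ is a compact Lie group, possibly trivial, that acts on the orbifold and preserves the given data.

\subsection{Cone divisors}
Let $\mu_m\subset U(1)$ be the group of $m$-th roots of unity.

\begin{defn}
A \emph{cone divisor of order} $m\geq2$ in an orbifold $\cO$ is a closed, cooriented suborbifold $D$ with the following property. Each point of $D$ has a chart
\[ (\C\times\R^d)/(\mu_m\times\Gamma) \]
in which $\mu_m$ acts only on $\C$, the finite group $\Gamma$ acts only on $\R^d$, and $D$ is the image of $\{0\}\times\R^d$.
\end{defn}

We regard $D$ as an orbifold with charts $\R^d/\Gamma$. Choose an invariant Euclidean structure on its normal bundle. The unit normal vectors, taken modulo $\mu_m$, form a principal circle orbibundle $S\to D$ whose fibers have length $2\pi/m$. An invariant tubular neighborhood identifies a punctured neighborhood of $D$ with $(0,r_0)\times S$. Closing up this end with the ordinary disc bundle of $S$ gives an orbifold $\cO'$, with charts $(\C\times\R^d)/\Gamma$ along $D$. We say that $\cO'$ is obtained by \emph{erasing} $D$.

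The equivariant diffeomorphism type of $\cO'$ does not depend on the choices. Indeed, any two tubular neighborhoods agree near $D$ up to an isometry of Euclidean normal bundles and an ambient isotopy of $\cO$. The usual proof of this fact rescales the normal directions and cuts off the resulting vector field, and it applies equally in orbifold charts and equivariantly.

\subsection{A model metric}
Fix a metric $g_D$ on $D$ and a connection form $\theta$ on $S$ that restricts to arc length on the fibers. For positive functions $h(s)$ and $f(s)$, consider the metric
\begin{equation}\label{eq:model}
ds^2+h(s)^2\theta^2+f(s)^2g_D
\end{equation}
on the product of an interval with $S$. Suppose that $f$ is a smooth even function. If $h(s)=s$ near $s=0$, then \eqref{eq:model} extends smoothly across $D$ in $\cO$. If $h(s)=ms$ near $s=0$, then it extends smoothly across $D$ in $\cO'$.

Let $U$ be a unit vector tangent to a fiber of $S$, and let $Y$ be a unit horizontal vector. Assume that $\frac12\leq f\leq1$ and $h\leq1$. O'Neill's formulas \cite[9.36]{Bes87} show that the Ricci tensor of a slice $\{s\}\times S$ has vertical, horizontal and mixed components of size $O(h^2)$, $O(1)$ and $O(h)$. The Ricci tensor of \eqref{eq:model} is therefore
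\begin{equation}\label{eq:modelricci}
\begin{aligned}
\Ric(\partial_s,\partial_s)&=-\frac{h''}{h}-d\,\frac{f''}{f},\\
\Ric(U,U)&=-\frac{h''}{h}-d\,\frac{f'h'}{fh}+O(h^2),\\
\Ric(Y,Y)&=-\frac{f''}{f}-(d-1)\frac{f'^2}{f^2}-\frac{f'h'}{fh}+O(1),\\
\Ric(U,Y)&=O(h),\qquad \Ric(\partial_s,U)=\Ric(\partial_s,Y)=0.
\end{aligned}
\end{equation}
The implied constants depend only on $g_D$ and $\theta$.

\begin{lemma}\label{lem:model}
There is a constant $\Lambda>0$ with the following property. Let $f(s)=1-\Lambda s^2$, and let $h$ be any smooth function with
\[ h(0)=0,\qquad h''\leq0,\qquad 1\leq h'\leq m. \]
Then \eqref{eq:model} has $\Ric\geq1$ for $0<s\leq1/\Lambda$.
\end{lemma}
\begin{proof}
Take $\Lambda\geq m$. For $s\leq1/\Lambda$ we have $\frac12\leq f\leq1$ and $h\leq ms\leq1$, so \eqref{eq:modelricci} applies. Since $sh'/h\geq1/m$,
\[ -\frac{h''}{h}\geq0,\qquad -\frac{f''}{f}\geq2\Lambda,\qquad -\frac{f'h'}{fh}\geq\frac{2\Lambda}{m},\qquad \frac{f'^2}{f^2}\leq16. \]
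As $d\geq1$, it follows that $\Ric\geq2\Lambda/m-C$, where $C$ is independent of $\Lambda$ and $h$. Choose $\Lambda$ large.
\end{proof}

The important feature of the lemma is its uniformity in $h$. The factor $f$ produces enough curvature along $D$ to absorb both the curvature of $D$ and that of its normal bundle, however sharply $h$ bends.

\subsection{The smoothing theorem}

\begin{theorem}\label{thm:smoothing}
Let $D$ be a cone divisor in $\cO$, and let $\cO'$ be obtained by erasing $D$. If $\cO$ has a $G$-invariant metric with $\Ric>0$, then so does $\cO'$.
\end{theorem}
\begin{proof}
Let $g$ be the given metric. We first deform $g$ so that it has the form \eqref{eq:model} near $D$, and then we change $h$.

In each chart, $D$ is the fixed set of the isometric action of $\mu_m$, so it is totally geodesic. Use the normal exponential map as the tubular neighborhood, and let $s$ be the distance to $D$. Let $g_D$ be the induced metric and $\theta$ the normal connection. With $\Lambda$ as in Lemma \ref{lem:model}, put
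\[ g_1=ds^2+s^2\theta^2+(1-\Lambda s^2)^2g_D. \]
This is a smooth metric near $D$ in $\cO$, and it has $\Ric\geq1$ there.

Take Fermi coordinates $(x,y)\in\R^2\times\R^d$ in a chart, and let $A$ be the matrix of the normal connection. Since $D$ is totally geodesic, both $g$ and $g_1$ equal
\[ |dx+Ax|^2+g_D+O(|x|^2). \]
Thus the smooth tensor $k=g_1-g$ satisfies $k=O(s^2)$ and $\partial k=O(s)$.

We interpolate with a logarithmic cutoff, as in the local flexibility lemma of Gromov and B\"ar--Hanke \cite{BH22}. Given $\eta>0$, choose $\chi(s)\in[0,1]$ with
\[ \chi=1\text{ near }0,\qquad \chi=0\text{ for }s\geq\eta,\qquad |s\chi'|+|s^2\chi''|\leq\eta. \]
A sufficiently slowly varying function of $\log s$ will do. Put $g_2=g+\chi k$. On $\{s\leq\eta\}$, the 1-jets of $g$, $g_1$ and $g_2$ differ by $O(\eta)$, and
\[ \partial^2g_2=(1-\chi)\,\partial^2g+\chi\,\partial^2g_1+O(\eta). \]
The Ricci tensor is an affine function of the second derivatives of the metric, with coefficients depending smoothly on the 1-jet. Hence
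\[ \Ric(g_2)=(1-\chi)\Ric(g)+\chi\Ric(g_1)+O(\eta). \]
The constant is uniform because $D$ is compact. For small $\eta$, then, $g_2$ has $\Ric>0$ on all of $\cO$. It equals $g_1$ on $\{s\leq s_1\}$ for some $0<s_1\leq1/\Lambda$.

Now fix a smooth concave function $H$ with $H(s)=ms$ near $0$ and $H(s)=s+1$ for $s\geq2$. Then $1\leq H'\leq m$. Fix also a cutoff $\tau$ that equals $1$ on $[0,s_1/2]$ and $0$ near $s_1$. For $0<\epsilon<s_1/4$, define
\[ h_\epsilon(s)=\begin{cases}\epsilon H(s/\epsilon)&0\leq s\leq s_1/2,\\ s+\epsilon\tau(s)&s_1/2\leq s\leq s_1.\end{cases} \]
This is a smooth function. On $\{s\leq s_1\}$, replace $g_2$ by
\[ ds^2+h_\epsilon(s)^2\theta^2+(1-\Lambda s^2)^2g_D. \]
The result is a smooth metric on $\cO'$, since $h_\epsilon=ms$ near $0$ and $h_\epsilon=s$ near $s_1$. On $\{s\leq s_1/2\}$ it has $\Ric\geq1$ by Lemma \ref{lem:model}. On $\{s_1/2\leq s\leq s_1\}$ it converges smoothly to $g_2$ as $\epsilon\to0$. So it has $\Ric>0$ for small $\epsilon$.

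Every tensor used was built from $g$ and $D$, so the new metric is $G$-invariant.
\end{proof}

\section{Fano Orbifolds}\label{section:fano}

Let $X$ be a smooth connected projective variety over $\C$ of dimension $n\geq2$. Let $D_1,\ldots,D_k$ be smooth prime divisors with normal crossings, and let $s_i$ be the canonical section of $\cO(D_i)$. We assume that the compact Lie group $G$ acts holomorphically on $X$ and preserves each $D_i$.

\subsection{Erasing the branch divisors}
Positive integers $m_1,\ldots,m_k$ determine a complex orbifold $\cX(m_1,\ldots,m_k)$ with underlying space $X$. Where $D_i$ has local equation $z_i=0$, its charts are given by $z_i=w_i^{m_i}$. Each $D_i$ with $m_i\geq2$ is a cone divisor of order $m_i$, and $\cX(1,\ldots,1)=X$. We need to know that erasing these divisors returns the original smooth structure.

\begin{prop}\label{prop:erase}
Suppose that $m_1\geq2$. The orbifold obtained by erasing $D_1$ from $\cX=\cX(m_1,\ldots,m_k)$ is equivariantly diffeomorphic to $\cY=\cX(1,m_2,\ldots,m_k)$.
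\end{prop}
\begin{proof}
Write $m=m_1$, and let $L$ be the restriction of $\cO(D_1)$ to $D_1\subset\cY$, with an invariant Hermitian metric. On a neighborhood of $D_1$ in $\cY$, choose an equivariant smooth retraction $p$ onto $D_1$. Choose also an equivariant complex-linear isomorphism $\cO(D_1)\cong p^*L$ that is the identity over $D_1$. Normal geodesics and parallel transport along them provide both.

The pair $(p,s_1)$ identifies a neighborhood of $D_1$ in $\cY$ with a disc bundle in $L$. In a local unitary frame of $L$, the fiber coordinate is
\[ \zeta=z_1u, \]
where $u$ is smooth and nowhere zero. In a chart of $\cX$ we have $z_1=w_1^m$, so $\zeta^{1/m}=w_1u^{1/m}$ is smooth. Together with $p$ it forms a coordinate system near $w_1=0$. Thus the same map is also a tubular neighborhood of $D_1$ in $\cX$. Its circle bundle $S$ is the circle bundle of $L$, and its radial coordinate is $|\zeta|^{1/m}$.

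It follows that $\cY$ and the erased orbifold are obtained by closing up the same end with the same disc bundle. They differ only in using the radial coordinates $|\zeta|$ and $|\zeta|^{1/m}$. Choose a diffeomorphism of the radial intervals that is linear near $0$ and equals $t\mapsto t^m$ near the outer end. It gives the required equivariant diffeomorphism.
\end{proof}

\subsection{Metrics on the underlying variety}
We use Yau's theorem \cite{Yau78} in its orbifold form; see \cite{BG08}. On a compact K\"ahler orbifold, every closed real $(1,1)$-form representing $2\pi c_1^{orb}$ is the Ricci form of a unique K\"ahler metric in each K\"ahler class. Suppose that $c_1^{orb}$ contains a $G$-invariant K\"ahler form $\omega$. Then the metric in the class of $\omega$ with Ricci form $2\pi\omega$ has $\Ric>0$, and it is $G$-invariant by uniqueness.

\begin{theorem}\label{thm:fano}
Suppose that
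\[ -\Big(K_X+\sum_i\big(1-\tfrac1{m_i}\big)D_i\Big) \]
is ample for some positive integers $m_i$. Then $X$ has a $G$-invariant Riemannian metric of positive Ricci curvature.
\end{theorem}
\begin{proof}
The displayed class is $c_1^{orb}$ of $\cX=\cX(m_1,\ldots,m_k)$. Let $\alpha$ be an invariant K\"ahler form on $X$ representing it. Choose invariant Hermitian metrics on the bundles $\cO(D_i)$, and put
\[ \omega=\alpha+\epsilon\sum_{m_i\geq2}\sqrt{-1}\,\partial\bar\partial\,|s_i|^{2/m_i}. \]
In a chart of $\cX$, the function $|s_i|^{2/m_i}$ is $|w_i|^2$ times a smooth positive function. The pullback of $\alpha$ is semipositive. Its kernel at a point is spanned by those $\partial/\partial w_i$ for which $w_i=0$ and $m_i\geq2$, and the sum above is positive definite on this kernel. By compactness, $\omega$ is a K\"ahler form on $\cX$ for small $\epsilon>0$.

Yau's theorem now gives an invariant metric with $\Ric>0$ on $\cX$. If $m_1\geq2$, then Theorem \ref{thm:smoothing} and Proposition \ref{prop:erase} give such a metric on $\cX(1,m_2,\ldots,m_k)$. This metric need not be K\"ahler, but Theorem \ref{thm:smoothing} does not require that. We may therefore erase $D_2,\ldots,D_k$ in turn and arrive at $X$.
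\end{proof}

\begin{rem}
A K\"ahler metric with $\Ric>0$ exists on $X$ only when $-K_X$ is ample. For example, the Hirzebruch surface $\mathbb F_a$ with $a\geq2$ has none for its given complex structure, although it satisfies the hypothesis of Theorem \ref{thm:fano}. So the smoothing must in general leave the K\"ahler category. It does so through the factor $f$ in \eqref{eq:model}, which is chosen without regard to the curvature of the normal bundle.
\end{rem}

\subsection{Small cone angles}
Write $D=\sum D_i$. The hypothesis of Theorem \ref{thm:fano} is easiest to meet when the $m_i$ are large.

\begin{cor}\label{cor:logCY}
Suppose there are positive integers $a_i$ such that
\begin{equation}\label{eq:small}
-(K_X+D)+t\sum_ia_iD_i
\end{equation}
is ample for all small $t>0$. Then $X$ has a $G$-invariant metric with $\Ric>0$. In particular, this holds if $-(K_X+D)$ is nef and $\sum a_iD_i$ is ample.
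\end{cor}
\begin{proof}
Let $N$ be a large common multiple of the $a_i$, and put $m_i=N/a_i$. The class in Theorem \ref{thm:fano} is then \eqref{eq:small} with $t=1/N$. The last statement follows because the sum of a nef class and an ample class is ample.
\end{proof}

Recall that a normal variety with an action of a connected reductive group is \emph{spherical} if a Borel subgroup has a dense orbit. Its \emph{colors} are the prime divisors that are stable under the Borel subgroup but not under the whole group. It is \emph{toroidal} if no color contains an orbit of the whole group.

\begin{cor}\label{cor:spherical}
Every smooth projective toroidal spherical variety has a metric with $\Ric>0$ that is invariant under a maximal compact subgroup.
\end{cor}
\begin{proof}
We may assume that the dimension is at least $2$, since the only curve that occurs is $\PP^1$. Let $D_i$ be the prime divisors stable under the whole group, and let $E_c$ be the colors. We use the following standard facts \cite{Bri97,Per14}.
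\begin{itemize}
\item The $D_i$ are smooth and have normal crossings.
\item $-K_X=\sum D_i+\sum n_cE_c$, with every $n_c\geq1$.
\item Each $E_c$ is base point free, and hence nef.
\item The $D_i$ and $E_c$ generate the effective cone.
\end{itemize}
An ample class lies in the interior of the effective cone. So there is an ample divisor $A=\sum a_iD_i+\sum b_cE_c$ with positive integer coefficients. The class \eqref{eq:small} equals $tA+\sum(n_c-tb_c)E_c$, which is ample for small $t>0$.
\end{proof}

\section{Toric Varieties and Their Torus Bundles}\label{section:toric}

\subsection{Toric varieties}
We refer to \cite{BP15,Ful93} for background. Let $X$ be a smooth projective toric variety, let $v_1,\ldots,v_k\in\Z^n$ be the primitive generators of the rays of its fan, and let $D_1,\ldots,D_k$ be the corresponding divisors.

\begin{theorem}\label{thm:toric}
Every smooth projective toric variety of positive dimension has a metric of positive Ricci curvature that is invariant under the compact torus.
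\end{theorem}
\begin{proof}
For $n=1$ we have $X=\PP^1$, so assume $n\geq2$. The $D_i$ are smooth, have normal crossings, and satisfy $K_X+\sum D_i=0$. An ample divisor $\sum a_iD_i$ corresponds to the polytope $\{x:\langle v_i,x\rangle+a_i\geq0\}$. After scaling this polytope and translating it by a lattice vector, we may assume that $0$ lies in its interior. Then all $a_i$ are positive, and Corollary \ref{cor:logCY} applies.
\end{proof}

By Delzant's theorem \cite{Del88}, the same conclusion holds for every closed symplectic toric manifold.

\subsection{Moment-angle manifolds}
Let $P\subset\R^n$ be a simple convex polytope with $k$ facets, where $n\geq1$. After a translation, we can write
\[ P=\{x:\langle\nu_i,x\rangle+1\geq0,\ i=1,\ldots,k\}. \]
Its \emph{moment-angle manifold} is
\[ Z_P=\{z\in\C^k:\text{there is }x\in P\text{ with }|z_i|^2=\langle\nu_i,x\rangle+1\text{ for all }i\}. \]
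This is a closed, simply connected manifold of dimension $k+n$, cut out transversally by quadrics, and the torus $T^k$ acts on it \cite{BP15}.

\begin{theorem}\label{thm:momentangle}
For every simple polytope $P$, the manifold $Z_P$ has a $T^k$-invariant metric of positive Ricci curvature.
\end{theorem}
\begin{proof}
By transversality, a small change in the $\nu_i$ does not change the equivariant diffeomorphism type of $Z_P$. So we may take the $\nu_i$ rational. After a linear change of coordinates, they generate the lattice $\Z^n$. They need not be primitive.

Let $K$ be the kernel of the homomorphism $T^k\to T^n$ given by $e_i\mapsto\nu_i$. It is a torus, with Lie algebra $\mathfrak k=\{\xi:\sum\xi_i\nu_i=0\}$. The manifold $Z_P$ is the level set
\begin{equation}\label{eq:level}
\sum_i\xi_i|z_i|^2=\sum_i\xi_i\qquad\text{for all }\xi\in\mathfrak k
\end{equation}
of the moment map of $K$. Since $P$ is simple, $K$ acts locally freely on $Z_P$. The quotient $\cX=Z_P/K$ is a K\"ahler orbifold, and its K\"ahler form $\omega$ pulls back to $\frac12d\beta$, where
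\[ \beta=\sum_i|z_i|^2\,d\arg z_i. \]

The anticanonical bundle of $\cX$ is associated to the character $\xi\mapsto\sum\xi_i$ of $K$. By \eqref{eq:level}, the invariant form $\beta$ takes the value $\sum\xi_i$ on the vector field generated by $\xi$. It is therefore a connection form for this character, and $c_1^{orb}(\cX)$ is a positive multiple of $[\omega]$. By Yau's theorem, $\cX$ has an invariant metric with $\Ric>0$. Lemma \ref{lem:adiabatic} below lifts this to $Z_P$.
\end{proof}

For bundles over manifolds, the following lemma is a case of a theorem of Gilkey, Park and Tuschmann \cite{GPT98}. We include a proof because our base is an orbifold.

\begin{lemma}\label{lem:adiabatic}
Let a torus $T$ act effectively on a closed, simply connected manifold $Z$, and let $K\subset T$ be a subtorus that acts locally freely. If $Z/K$ has a $T$-invariant metric $g$ with $\Ric>0$, then so does $Z$.
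\end{lemma}
\begin{proof}
Choose a basis $\xi_a$ of $\mathfrak k$ and a $T$-invariant connection $\Theta=(\Theta^a)$. By the Hodge decomposition on $Z/K$, we can subtract invariant basic 1-forms so that the curvature forms $\Omega^a=d\Theta^a$ are harmonic.

These forms are linearly independent. If $\sum c_a\Omega^a=0$, then $\sum c_a\Theta^a$ is closed, so it equals $du$ for some function $u$ on $Z$. Evaluating on $\xi_a$ at a maximum of $u$ gives $c_a=0$. Write $\langle\Omega^a,\Omega^b\rangle=\sum_{i,j}\Omega^a_{ij}\Omega^b_{ij}$ in an orthonormal frame. The matrix $B_{ab}$ of mean values of the functions $\frac14\langle\Omega^a,\Omega^b\rangle$ is then positive definite. With $\Delta=\tr\nabla^2$, let $q_{ab}$ be the function of mean zero on $Z/K$ that solves
\[ \tfrac12\Delta q_{ab}=\tfrac14\langle\Omega^a,\Omega^b\rangle-B_{ab}. \]
It is invariant by uniqueness. Define
\[ \widehat g_\dd=\pi^*g+\sum_{a,b}h_{ab}\Theta^a\Theta^b,\qquad h=\dd^2(I+\dd^2q). \]
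Up to an overall scale, this is a perturbation of the adiabatic metric $g_\dd$.

For a metric of this form, O'Neill's formulas \cite[9.36]{Bes87} give the following, with $\rho=(\det h)^{1/2}$ and repeated indices summed:
\begin{align*}
\Ric_{ij}&=\Ric(g)_{ij}-\tfrac12h_{ab}\Omega^a_{il}\Omega^b_{jl}-\nabla_i\nabla_j\log\rho-\tfrac14\tr(h^{-1}\partial_ih\,h^{-1}\partial_jh),\\
\Ric_{ab}&=-\tfrac12\rho^{-1}\nabla_l(\rho\,\partial_lh_{ab})+\tfrac12(\partial_lh\,h^{-1}\partial_lh)_{ab}+\tfrac14h_{ac}h_{be}\langle\Omega^c,\Omega^e\rangle,\\
\Ric_{ai}&=\tfrac12\rho^{-1}\nabla_l(\rho\,h_{ab}\Omega^b_{il}).
\end{align*}
The forms $\Omega^b$ are coclosed, so $\Ric_{ai}=O(\dd^4)$. By the choice of $q$, we have $\Ric_{ab}=\dd^4B_{ab}+O(\dd^6)$. Use a horizontal orthonormal frame together with the vectors $\dd^{-1}\xi_a$. In this frame the Ricci tensor is
\[ \begin{pmatrix}\Ric(g)+O(\dd^2)&O(\dd^3)\\ O(\dd^3)&\dd^2B+O(\dd^4)\end{pmatrix}. \]
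This is positive definite for small $\dd$.
\end{proof}

\subsection{String toric varieties}
By Theorem \ref{thm:toric}, Stolz's conjecture predicts that every string projective toric variety has vanishing Witten genus. We prove a stronger statement. The idea of testing $p_1=2\,\mathrm{ch}_2$ on surfaces swept out by rational curves comes from de Jong and Starr \cite{dJS07}.

\begin{theorem}\label{thm:string}
Let $X$ be a smooth projective toric variety of positive dimension with $p_1(X)=0\in H^4(X;\Q)$. Then $X$ is a toric $\PP^1$-bundle. In particular, its Pontryagin numbers and its Witten genus vanish.
\end{theorem}
\begin{proof}
Assume $n\geq2$. We have $p_1(X)=\sum D_i^2$. The group $H^4(X;\Q)$ is the quotient of $\operatorname{Sym}^2H^2(X;\Q)$ by the products $D_iD_j$ with $D_i\cap D_j=\emptyset$. Moreover, $H^2(X;\Q)$ is dual to the space of linear relations $\sum c_iv_i=0$. The hypothesis therefore gives constants $\gamma_{ij}$ such that
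\begin{equation}\label{eq:quadratic}
\sum_ic_i^2=\sum_{D_i\cap D_j=\emptyset}\gamma_{ij}c_ic_j\qquad\text{whenever }\sum c_iv_i=0.
\end{equation}

A \emph{primitive collection} is a minimal set of generators $v_i$ that does not span a cone of the fan. By \cite[Proposition 3.2]{Bat91}, every smooth projective toric variety has a primitive collection whose elements sum to zero. Apply \eqref{eq:quadratic} to this relation. The left side is positive, so the collection contains a pair $v_a,v_b$ with $D_a\cap D_b=\emptyset$. By minimality, the collection is this pair. Hence $v_b=-v_a$.

Let $\psi_i$ be the function on $\R^n$ that is linear on each cone and satisfies $\psi_i(v_j)=\delta_{ij}$. It is the piecewise linear function of $D_i$, and $u=\sum\psi_i(u)v_i$ for every $u$. We claim that
\begin{equation}\label{eq:translation}
\psi_i(u+tv_a)=\psi_i(u)\qquad\text{for }i\neq a,b,\quad u\in\R^n,\quad t\in\R.
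\end{equation}
By continuity, it suffices to prove this on each rational plane $V$ containing $v_a$.

Intersect the fan with $V$, and refine the result to a smooth fan. This gives a smooth projective toric surface $Y$ and a morphism $\varphi:Y\to X$. Since $\pm v_a$ span rays, the projection $V\to V/\R v_a$ defines a ruling $Y\to\PP^1$. Let $F$ be the class of a fiber. A divisor on $Y$ with piecewise linear function $\psi$ has degree $\psi(v_a)+\psi(-v_a)$ on $F$. So the classes $\varphi^*D_i$ for $i\neq a,b$, and also $\varphi^*(D_a-D_b)$, are orthogonal to $F$. Since $D_aD_b=0$,
\[ 0=\varphi^*p_1(X)=\sum_{i\neq a,b}(\varphi^*D_i)^2+\big(\varphi^*(D_a-D_b)\big)^2. \]

We have $F^2=0$. By the Hodge index theorem, a class orthogonal to $F$ has nonpositive square, and its square is zero only if it is a multiple of $F$. Thus $\varphi^*D_i$ is a multiple of $F$ for $i\neq a,b$. This means that $\psi_i|_V$ is the sum of a linear function and a function pulled back from $V/\R v_a$ that vanishes at $0$. The linear function vanishes on $v_a$, because $\psi_i(v_a)=0$. This proves \eqref{eq:translation}.

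Now let $\sigma$ be a cone containing neither $v_a$ nor $v_b$, and let $u$ lie in its relative interior. By \eqref{eq:translation} and the identity $u=\sum\psi_i(u)v_i$,
\[ (\psi_a-\psi_b)(u+tv_a)=t. \]
For $t>0$, the smallest cone containing $u+tv_a$ must then contain both $\sigma$ and $v_a$. For $t<0$, it contains $\sigma$ and $v_b$. So the fan consists of the cones $\sigma$, $\sigma+\R_{\geq0}v_a$ and $\sigma+\R_{\geq0}v_b$. The cones $\sigma$ project to a smooth complete fan in $\R^n/\R v_a$, and $X$ is a toric $\PP^1$-bundle over the corresponding variety.

Such a bundle is the sphere bundle of a real vector bundle of rank $3$, so it bounds. All Pontryagin numbers of $X$ therefore vanish, and so does the Witten genus.
\end{proof}

\end{document}
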